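\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\RR{\mathcal R}
\def\A{\mathcal A}
\def\T{\mathbf T}
\def\eps{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}
\title[Universality of the two-weight problem]{On the universality of the two-weight problem for strong maximal operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Strong maximal operator; multilinear fractional strong maximal operator; two-weight inequalities; testing conditions; doubling weights}

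\begin{abstract}
In this paper, the two-weight problem for the strong maximal operator, its fractional and multilinear versions, and the product fractional integral is studied in the range $q\le p$. It is shown to contain the boundedness problem for arbitrary nonnegative matrices. For every such matrix $a$ we construct weights on $\R^n$, $n\ge2$, for which the operator norm from $L^{p,r}(\sigma)$ to $L^{p,s}(w)$ is comparable to the norm of $a$ from $\ell^r$ to $\ell^s$, simultaneously for all $1\le r\le p\le s\le\infty$. Both weights may be taken doubling; alternatively, $w$ may be taken in the rectangular $A_\infty$ class. As a consequence, Sawyer's testing condition does not characterize the two-weight inequality for the strong maximal operator, even when it is imposed on all measurable sets and combined with the weak type inequality.
\end{abstract}
\maketitle

\section{Introduction}

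The strong maximal operator goes back to Jessen, Marcinkiewicz and Zygmund \cite{JMZ}. Its one-weight inequalities are governed by the rectangular $A_p$ condition. Multilinear versions were obtained by Grafakos, Liu, P\'erez and Torres \cite{GLPT} and by Cao, Xue and Yabuta \cite{CXY}, and quantitative bounds have recently been studied by Lerner \cite{L} and by Ombrosi and Rey \cite{OR}. Much less is known about the two-weight problem, which Sawyer solved for cubes in 1982 \cite{S1} and took up for rectangles in the same year \cite{S2}.

\begin{definition}(\cite{CXY}, \cite{SW})
Let $\RR$ be the family of rectangles in $\R^n$ with sides parallel to the axes. For $0\le\alpha<mn$, the multilinear fractional strong maximal operator is
\[
\mathcal M_{\RR,\alpha}(f_1,\dots,f_m)(x)=\sup_{x\in R\in\RR}\ \prod_{i=1}^m|R|^{\frac{\alpha}{mn}-1}\int_R|f_i|.
\]
We write $M_{\RR,\alpha}$ when $m=1$, and $M_\RR=M_{\RR,0}$. For $0<\alpha<n$, the product fractional integral is
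\[
I_{\RR,\alpha}f(x)=\int_{\R^n}f(y)\prod_{i=1}^n|x_i-y_i|^{\frac\alpha n-1}\,dy.
\]
\end{definition}

Let $1<p_1,\dots,p_m<\infty$ and $\frac1p=\frac1{p_1}+\dots+\frac1{p_m}$. The two-weight problem asks for which weights
\begin{equation}\label{two}
\big\|\mathcal M_{\RR,\alpha}(f_1\sigma_1,\dots,f_m\sigma_m)\big\|_{L^q(w)}\le C\prod_{i=1}^m\|f_i\|_{L^{p_i}(\sigma_i)}.
\end{equation}
The notation of \cite{CXY} is $\nu=w$ and $\omega_i^{1-p_i'}=\sigma_i$. Three known results frame the problem.

\medskip
\noindent\textbf{Theorem A} (\cite{S1}).
Let $1<p\le q<\infty$, and let $M_\alpha$ be the fractional maximal operator over cubes. Then $f\mapsto M_\alpha(f\sigma)$ is bounded from $L^p(\sigma)$ to $L^q(w)$ if and only if
$\|\chi_QM_\alpha(\chi_Q\sigma)\|_{L^q(w)}\le C\sigma(Q)^{1/p}$ for all cubes $Q$.

\medskip
\noindent\textbf{Theorem B} (\cite{J}).
Let $1<p<\infty$, and suppose that the operator $M_\RR^\sigma f(x)=\sup_{R\ni x}\sigma(R)^{-1}\int_R|f|\sigma$ is bounded on $L^p(\sigma)$. Then $f\mapsto M_\RR(f\sigma)$ is bounded from $L^p(\sigma)$ to $L^p(w)$ if and only if
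\begin{equation}\label{sawyer}
\int_\Omega M_\RR(\chi_\Omega\sigma)^p\,w\le C\sigma(\Omega)\qquad\text{for every union of rectangles }\Omega.
\end{equation}

\medskip
\noindent\textbf{Theorem C} (\cite{CXY}; see also \cite{TY}).
Let $0<\alpha<mn$ and $p<q<\infty$, and let $\sigma_1,\dots,\sigma_m$ be doubling on rectangles. Then \eqref{two} holds if and only if
\[
\sup_{R\in\RR}|R|^{\frac\alpha n-m}w(R)^{1/q}\prod_{i=1}^m\sigma_i(R)^{1/p_i'}<\infty.
\]

Theorem C is proved in those papers under a weaker, reverse doubling assumption. It leaves out the range $q\le p$, and in particular the classical case $m=1$, $\alpha=0$, $q=p$. The natural candidate in that case is Sawyer's condition \eqref{sawyer}. The hypothesis of Theorem B holds when $\sigma$ is a rectangular $A_\infty$ weight, by R.~Fefferman \cite{F}. To our knowledge it has remained open whether this hypothesis can be dropped, replaced by doubling, or replaced by an $A_\infty$ condition on $w$ of the kind used in the bump theorem of P\'erez \cite{P}.

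The closest earlier work concerns related operators. Carleson \cite{C} showed that single rectangles do not suffice for Carleson measures on the bidisc. Sawyer \cite{S3} needed three conditions for the two-dimensional Hardy operator. Sawyer and Wang \cite{SW} showed that the condition in Theorem C is insufficient for general measures. Most relevant here, Mozolyako, Psaromiligkos and Volberg \cite{MPV} constructed non-doubling measures and coefficients on the bi-tree for which testing on sets does not imply the Carleson embedding. When the coefficients have product form, box conditions do suffice; see \cite{AMPVZ}, \cite{PP}.

In this paper we answer the three questions above in the negative, and we show that the obstruction is not particular to \eqref{sawyer}. Every nonnegative matrix can be realized, up to equivalence of norms, by the strong maximal operator and a pair of doubling weights. In this realization, testing on sets sees only the $\ell^p$ norms of the columns, and the weak type inequality sees only the $\ell^{p'}$ norms of the rows. Thus Theorem C marks a sharp threshold. For doubling weights and $q>p$ the simplest condition is sufficient, while for $q\le p$ any characterization would also characterize the norm of an arbitrary nonnegative matrix.

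The proof first passes to a finite cover of the matrix, which is the incidence matrix of points and axis-parallel lines in a grid of high dimension. Reading the coordinates of the grid forwards in $x_1$ and backwards in $x_2$ turns lines into rectangles. This is van der Corput's digit reversal; constructions of this type appear in incidence problems for boxes \cite{Ch}, \cite{BCSTT}. Each point is then spread into a doubling weight from which its coordinates can be read with high probability. Here we use Kahane's device \cite{K} of leaving the extreme digits unbiased. Nazarov's remodeling, see \cite{KT}, serves a similar purpose for singular integrals.

Section 2 contains the definitions and the statements. Theorems \ref{main} and \ref{multi} are proved in Sections 3 and 4. The consequences for testing conditions are derived in Section 5.

\section{Definitions and main results}

A weight is a nonzero, nonnegative, locally integrable function. We identify it with the measure it defines.

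\begin{definition}[\textbf{Doubling and $A_{\infty,\RR}$ weights}]
A weight $w$ is \emph{doubling} if $w(2R)\le Cw(R)$ for all $R\in\RR$. It belongs to $A_{\infty,\RR}$ if, for some $\tau>1$ and all $R\in\RR$,
\[
\Big(\frac1{|R|}\int_Rw^\tau\Big)^{1/\tau}\le \frac C{|R|}\int_Rw.
\]
\end{definition}

Each of these properties passes to tensor products. Each also passes, with the same constants, to locally integrable sums.

\begin{definition}[\textbf{Lorentz and matrix norms}]
For $1\le r\le\infty$ put
\[
\|f\|_{L^{p,r}(\sigma)}=\big\|\lambda\,\sigma(\{|f|>\lambda\})^{1/p}\big\|_{L^r(d\lambda/\lambda)}.
\]
Given $p$, $\sigma$, $w$ and an operator $U$, let $\|U\|_{r,s}\in[0,\infty]$ be the norm of $f\mapsto U(f\sigma)$ from $L^{p,r}(\sigma)$ to $L^{p,s}(w)$. For a matrix $a=(a_{jk})$, let $\|a\|_{r,s}\in[0,\infty]$ be its norm from $\ell^r$ to $\ell^s$.
\end{definition}

Our main results are the following.

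\begin{theorem}[\textbf{Universality of $M_{\RR,\alpha}$ and $I_{\RR,\alpha}$}]\label{main}
Let $n\ge2$, $0\le\alpha<n$ and $1<p<\infty$. For every nonzero matrix $a=(a_{jk})_{j,k\ge1}$ with nonnegative entries there are weights $\sigma,w$ on $\R^n$ such that
\[
C^{-1}\|a\|_{r,s}\le\|M_{\RR,\alpha}\|_{r,s}\le C\|a\|_{r,s}\qquad\text{for all }1\le r\le p\le s\le\infty.
\]
If $\alpha>0$, the same holds for $I_{\RR,\alpha}$, with the same weights. One may require either of the following:
\begin{enumerate}
\item[(D)] $\sigma$ and $w$ are doubling;
\item[(A)] $w\in A_{\infty,\RR}$.
\end{enumerate}
The constant $C$, and the constants in \textup{(D)} and \textup{(A)}, depend only on $n,\alpha,p$.
\end{theorem}

\begin{theorem}[\textbf{Universality of $\mathcal M_{\RR,\alpha}$ for $q\le p$}]\label{multi}
Let $n\ge2$, $m\ge1$, $0\le\alpha<mn$, $1<p_1,\dots,p_m<\infty$ and $0<q\le p$, where $\frac1p=\sum_i\frac1{p_i}$. Let $a^1,\dots,a^m$ be finite nonnegative matrices with the same number of rows, and suppose that the best constant $\mathfrak N$ in
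\[
\Big\|\prod_{i=1}^m(a^iF_i)\Big\|_{\ell^q}\le\mathfrak N\prod_{i=1}^m\|F_i\|_{\ell^{p_i}}
\]
is positive. Then there are doubling weights $\sigma_1,\dots,\sigma_m,w$ for which the best constant in \eqref{two} lies between $C^{-1}\mathfrak N$ and $C\mathfrak N$. Here $C$ and the doubling constants depend only on $n,m,\alpha,q$ and the $p_i$.
\end{theorem}

\begin{corollary}[\textbf{Failure of Sawyer's condition}]\label{fail}
Let $n\ge2$, $0\le\alpha<n$ and $1<p<\infty$. There are pairs of weights such that
\begin{equation}\label{sets}
\int_{\R^n}M_{\RR,\alpha}(\chi_E\sigma)^p\,w\le C\sigma(E)\qquad\text{for every measurable set }E,
\end{equation}
and such that the operator $f\mapsto M_{\RR,\alpha}(f\sigma)$ has either of the following behaviours:
\begin{enumerate}
\item[(i)] it is not bounded from $L^p(\sigma)$ to $L^{p,\infty}(w)$;
\item[(ii)] it is bounded from $L^{p,r}(\sigma)$ to $L^{p,s}(w)$ whenever $1\le r\le p\le s\le\infty$ and $r<s$, but not from $L^p(\sigma)$ to $L^p(w)$.
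\end{enumerate}
In each case one may require \textup{(D)} or \textup{(A)}. If $\alpha>0$, the same holds for $I_{\RR,\alpha}$.
\end{corollary}

\begin{remark}
Theorem \ref{main} is false for $n=1$, by Theorem A. For $\alpha=0$ one cannot require $\sigma\in A_{\infty,\RR}$, by Theorem B and \cite{F}. We do not claim that (D) and (A) can be arranged together.
\end{remark}

\section{Proof of Theorem 2.1}

Fix $0\le\beta<1$, $1<p_-<p_+<\infty$ and $q>0$. The parameter $q$ matters only in Section 4. The constants $C$ and $c$, and those implicit in $\approx$, depend only on these numbers and on $n$. We write $\br x=1+|x|$.

On the line, let $Tg=|x|^{\beta-1}*|g|$ if $\beta>0$, and let $T$ be the uncentered Hardy--Littlewood maximal operator if $\beta=0$. On $\R^n$, let $\T$ be the composition of $n$ copies of $T$, one in each variable. Then $\T$ is sublinear and
\begin{equation}\label{major}
|R|^{\beta-1}\int_R|f|\le\T f(x),\qquad x\in R\in\RR.
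\end{equation}
Let $[\sigma,w]_r$ be the norm of $f\mapsto\T(f\sigma)$ from $L^r(\sigma)$ to $L^r(w)$. We use the same notation on the line. By Fubini's theorem,
\begin{equation}\label{tensor}
[\mu_1\otimes\dots\otimes\mu_n,\ \nu_1\otimes\dots\otimes\nu_n]_r\le\prod_{i=1}^n[\mu_i,\nu_i]_r.
\end{equation}

We begin with a combinatorial lemma. A \emph{line} in a finite grid $H^D$ is a set obtained by fixing all coordinates but one.

\begin{lemma}\label{cover}
Let $(d_{jk})$ be a finite matrix of positive integers. There are a grid $H^D$, with $|H|=2^h$ for some $h\ge1$, disjoint sets $V_k$ of points and disjoint sets $\mathcal L_j$ of lines, all of the same cardinality $P$, with the following property. Every line of $\mathcal L_j$ contains exactly $d_{jk}$ points of $V_k$, and every point of $V_k$ lies on exactly $d_{jk}$ lines of $\mathcal L_j$.
\end{lemma}

\begin{proof}
Take $N\ge\max d_{jk}$. Let $X$ be the set of pairs $(k,x)$ and $Y$ the set of pairs $(j,y)$, where $x,y\in\Z/N\Z$. For $\zeta=(j,y)\in Y$ put
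\[
B_\zeta=\{(k,x)\in X:\ x-y\in\{0,\dots,d_{jk}-1\}\}.
\]
Let $H$ be the group of all subsets of $X$ under symmetric difference, written $+$. Let $H_\zeta$ be the subgroup of subsets of $B_\zeta$ of even cardinality. Index the coordinates of the grid by $\{0\}\cup Y$, and for $\xi\in X$ put
\[
V^\xi=\Big\{v:\ v_\zeta\in H_\zeta\text{ for all }\zeta\in Y,\quad v_0+\sum_{\zeta\in Y}v_\zeta=\{\xi\}\Big\}.
\]
These sets are disjoint, and each has $P'=\prod_\zeta|H_\zeta|$ elements.

Let $\mathcal L^\zeta$ be the set of lines in direction $\zeta$ that meet $V^\xi$ for some $\xi\in B_\zeta$. Suppose that such a line passes through $v\in V^\xi$. A point of the line in $V^{\xi'}$ must be obtained by adding $\{\xi\}+\{\xi'\}$ to $v_\zeta$. The result stays in $H_\zeta$ exactly when $\xi'\in B_\zeta$. So each line of $\mathcal L^\zeta$ meets $V^{\xi'}$ once if $\xi'\in B_\zeta$, and not at all otherwise. In particular $|\mathcal L^\zeta|=P'$. Now take $V_k=\bigcup_xV^{(k,x)}$, $\mathcal L_j=\bigcup_y\mathcal L^{(j,y)}$ and $P=NP'$.
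\end{proof}

Next we need weights on the line that detect prefixes of words. A \emph{word} is a finite sequence of the letters $1,2$. We write $|t|$ for its length, and $t\preceq u$ if $t$ is a prefix of $u$.

\begin{definition}[\textbf{Coding system}]\label{system}
Let $\gamma>\beta$ and $\eps\ge0$ be fixed. Given $L\ge1$ and $0<\delta<1$, a \emph{coding system} consists of a number $\Lambda>1$, weights $\mu_u$ ($|u|=L$) and $\nu_t$ ($0\le|t|\le L$) on $\R$, and finite families $\mathcal I_t$ of disjoint subintervals of $[0,1)$, with unions $G_t$, such that:
\begin{enumerate}
\item[(a)] Each weight is bounded by some multiple of $\br x^{-\gamma}$. The sets $G_u$, $|u|=L$, are disjoint, $\mu_u([0,1))=1$, and $\mu_u(G_u)\ge1-\delta$.
\item[(b)] If $t\preceq u$, then $G_u\subset G_t$, and $\mu_u(I)=\nu_t(I)\ge\Lambda^{|t|}|I|^{1-\beta}$ for all $I\in\mathcal I_t$.
\item[(c)] For $p_-\le r\le p_+$,
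\[
[\mu_u,\br x^{\eps r}\nu_t]_r\le\begin{cases}C\Lambda^{|t|},&t\preceq u,\\ \delta\Lambda^{|t|},&\text{otherwise.}\end{cases}
\]
\end{enumerate}
\end{definition}

The constant in (c) must not depend on $L$ or $\delta$. The multiples in (a) may depend on them.

\begin{lemma}\label{doubling}
Let $\eps=(1-\beta)/2$. There is $\gamma>\beta$ such that, for all $L$ and $\delta$, there is a coding system whose weights are doubling with constant $C$ and satisfy $\int\br x^{-\eps q}\nu_t\le C$.
\end{lemma}

\begin{proof}
\noindent\textbf{$\bullet$ Parameters.}
Fix an integer $b$ with $b^\eps\ge4$ and $b^{\eps q}\ge4$. Then $b\ge b^{1-\beta}\ge16$. For $e\in\{1,2,3,4\}$ let $\pi_e$ be the probability vector on the digits $\{0,\dots,b-1\}$ that gives mass $1/b$ to each of the \emph{extreme} digits $0$ and $b-1$, mass $\theta=1-2/b-(b-3)\eta$ to $e$, and mass $\eta$ to every other digit. Fix $\eta>0$ so small that
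\[
\theta\ge\tfrac12,\qquad b^2\eta\le1,\qquad b\eta^{1/p_+}\le\tfrac14,\qquad b\eta^{1/p_-'}\le\tfrac14,
\]
and that the entropy of $\pi_e$ is less than $\log16$. The last condition can be met because $\pi_e$ tends to a vector supported on three digits as $\eta\to0$. For $e\ne e'$, $p_-\le r\le p_+$ and every digit $d$ we then have $b^{2-2\beta}\pi_e(d)\pi_{e'}(d)\le1$ and
\begin{equation}\label{decay}
b^{1-\beta}\pi_e(d)^{1/r'}\pi_{e'}(d)^{1/r}\le\begin{cases}1,&d\text{ extreme},\\ 1/4,&\text{otherwise.}\end{cases}
\end{equation}

Let $Q_0=[0,1)$, and let $Q_k$ be the interval of length $b^k$ whose $b$-adic child with digit $1$ is $Q_{k-1}$. These intervals exhaust $\R$. We work with the grid formed by them and their $b$-adic descendants. To split the mass of an interval \emph{with target $e$} means to give the fraction $\pi_e(d)$ to its child with digit $d$.

\smallskip
\noindent\textbf{$\bullet$ Stopping intervals.}
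Let $\Lambda>b$ be large. We define families $\mathcal J_t$ of disjoint grid intervals, and masses $m(J)$, such that
\begin{equation}\label{stop}
\Lambda^{|t|}\le|J|^{\beta-1}m(J)\le b\Lambda^{|t|},\qquad J\in\mathcal J_t.
\end{equation}
Start with $\mathcal J_\emptyset=\{Q_0\}$ and $m(Q_0)=1$. Suppose that $J\in\mathcal J_t$ with $|t|<L$. For $e=1,2$ let $m_e$ be the measure on $J$ obtained by splitting $m(J)$ with target $e$ at every step. Put $A_e(I)=|I|^{\beta-1}m_e(I)$. The product $A_1A_2$ does not increase from an interval to its children, so $A_1A_2\le b^2\Lambda^{2|t|}$.

Take the maximal $I\subset J$ with $\max(A_1(I),A_2(I))\ge\Lambda^{|t|+1}$. For each of them, exactly one letter $e$ has $A_e(I)\ge\Lambda^{|t|+1}$. Put $I$ in $\mathcal J_{te}$ and set $m(I)=m_e(I)$. Then \eqref{stop} holds for $I$, since one step multiplies $A_e$ by at most $b$. The other letter $e'$ satisfies $m_{e'}(I)\le b^2\Lambda^{-2}m_e(I)$.

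Under $m_e$ the digits are independent with law $\pi_e$. Along the intervals containing a point, $\log A_e$ is therefore a random walk. Its mean step is $(1-\beta)\log b$ minus the entropy of $\pi_e$, which is positive. By the law of large numbers, the selected intervals carry all the mass of $m_e$. Those assigned to the other letter carry at most $b^2\Lambda^{-2}m(J)$. It follows that
\[
\sum_{J\in\mathcal J_u}m(J)\ge(1-b^2\Lambda^{-2})^L>1-\delta\qquad(|u|=L)
\]
if $\Lambda$ is large. Choose $N$ such that these sums still exceed $1-\delta$ when restricted to $|J|\ge b^{-N}$. Put $\mathcal I_t=\{J\in\mathcal J_t:|J|\ge b^{-N}\}$.

\smallskip
\noindent\textbf{$\bullet$ The weights.}
For a grid interval $I\subset Q_0$, the words $t$ such that $I$ lies in a member of $\mathcal J_t$ are the prefixes of a single word. We call this word the \emph{label} of $I$. The \emph{active} intervals are the $Q_k$, $k\ge1$, and the grid intervals in $Q_0$ of length greater than $b^{-N}$.

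All our weights give mass $1$ to $Q_0$, split $Q_k$ with target $1$ for $k\ge1$, and are constant on every inactive interval. Let $I\subset Q_0$ be active, with label $t'$.
\begin{itemize}
\item The weight $\mu_u$ splits $I$ with target $e$ if $t'e\preceq u$, and with target $3$ if there is no such letter $e$.
\item The weight $\nu_t$ splits $I$ with target $e$ if $t'e\preceq t$, and with target $4$ if there is no such letter $e$.
\end{itemize}
By induction on $|t|$, we have $\mu_u(J)=\nu_t(J)=m(J)$ for $t\preceq u$ and $J\in\mathcal I_t$. This gives (b).

Outside $Q_0$ all the weights coincide. On $Q_k\setminus Q_{k-1}$ we have $\br x\approx b^k$, and the weights are comparable to $(\theta b)^{-k}$. Define $\gamma$ by $b^\gamma=\theta b$. Then $\gamma>\beta$, and (a) follows. Since $\nu_t(Q_k)=\theta^{-k}\le2^k$ and $b^{\eps q}\ge4$, we also get $\int\br x^{-\eps q}\nu_t\le C$.

Two adjacent grid intervals of equal length are reached from two siblings by extreme digits only. An extreme child always receives the fraction $1/b$. Hence the two masses differ by a factor of at most $1/\eta$. The masses of a parent and a child also differ by at most this factor. So the weights are doubling, with a constant depending only on $b$ and $\eta$.

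\smallskip
\noindent\textbf{$\bullet$ A Carleson estimate.}
Fix $\mu=\mu_u$, $\nu=\nu_t$ and $r$. Let $l$ be the length of the longest common prefix of $t$ and $u$. Let $\mathcal T$ be the family of grid intervals in $Q_0$ of length at least $b^{-N}$, and put
\[
\A(I)=|I|^{\beta-1}\mu(I)^{1/r'}\nu(I)^{1/r}.
\]
Call $I\in\mathcal T$ \emph{joint} if it is active and the two weights split it with the same target. For an active $I$ this means that its label is a proper prefix of the longest common prefix of $t$ and $u$. So the ancestors in $Q_0$ of a joint interval are joint. Consequently, for a joint $I$ with target $e$, we have $\mu(I)=\nu(I)=m_e(I)$, and $\A(I)<\Lambda^l$ by the stopping rule. Below an interval that is not joint, $\A$ does not increase, by \eqref{decay}. As $\A(Q_0)=1$, we conclude that
\begin{equation}\label{sup}
\A(I)\le K:=b\Lambda^l,\qquad I\in\mathcal T.
\end{equation}

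Let $\lambda$ be either $\mu$ or $\nu$. Let $I\in\mathcal T$ be active, and let $I'$ run over its children. If $I$ is joint, the target child alone gives
\[
\sum_{I'}\A(I')\lambda(I')\ge\theta^2b^{1-\beta}\A(I)\lambda(I)\ge2\A(I)\lambda(I).
\]
If $I$ is not joint, \eqref{decay} gives
\[
\sum_{I'}\A(I')\lambda(I')\le\Big(\frac2b+\frac14\Big)\A(I)\lambda(I)\le\frac12\A(I)\lambda(I).
\]
Put $B(I)=3K-\A(I)$ for joint $I$, and $B(I)=2\A(I)$ for the other $I\in\mathcal T$. Then $\A\le B\le3K-\A$ on $\mathcal T$. The last two displays show that, for active $I\in\mathcal T$,
\[
B(I)\lambda(I)\ge\A(I)\lambda(I)+\sum_{I'}B(I')\lambda(I').
\]
Iterating this inequality, we obtain
\begin{equation}\label{carl}
\sum_{I\in\mathcal T,\ I\subset J}\A(I)\lambda(I)\le3K\lambda(J),\qquad J\in\mathcal T,\quad\lambda\in\{\mu,\nu\}.
\end{equation}

\smallskip
\noindent\textbf{$\bullet$ Proof of (c).}
Let $g\ge0$, and let $g_\mu$ be its uncentered maximal function with respect to $\mu$. Then $\|g_\mu\|_{L^r(\mu)}\le C\|g\|_{L^r(\mu)}$. Put $A(I)=|I|^{\beta-1}\mu(I)$. By doubling,
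\[
|I|^{\beta-1}\int_{3I}g\mu\le CA(I)\inf_Ig_\mu.
\]
Up to a constant, $T(g\mu)(x)$ is at most the sum of these quantities over the grid intervals containing $x$ if $\beta>0$, and at most their supremum if $\beta=0$. Let $I_x$ be the maximal inactive interval containing $x$. Since $\mu$ is constant on $I_x$, the intervals inside $I_x$ contribute at most $CA(I_x)g_\mu(x)$ in both cases. Also,
\[
A(Q_k)=(b^{\beta-1}/\theta)^k\le b^{-\eps k}.
\]

Outside $Q_0$ it follows that $\br x^\eps T(g\mu)\le Cg_\mu$. This suffices there, because $\nu=\mu$. On $Q_0$ it follows that
\[
T(g\mu)(x)\le CA(I_x)g_\mu(x)+C\sum_{I\in\mathcal T}A(I)\chi_I(x)\inf_Ig_\mu.
\]
Both weights are constant on $I=I_x$, so $\int_IA(I)^rg_\mu^r\,\nu=\A(I)^r\int_Ig_\mu^r\,\mu$. By \eqref{sup}, the first term has $L^r(\nu)$ norm at most $CK\|g\|_{L^r(\mu)}$.

Pair the sum with a function $\varphi\ge0$ of norm one in $L^{r'}(\nu)$. Write $\br{\,\cdot\,}_{I,\lambda}$ for averages over $I$ with respect to $\lambda$. Since $A(I)\nu(I)=\A(I)\mu(I)^{1/r}\nu(I)^{1/r'}$, H\"older's inequality bounds the pairing by
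\[
\Big(\sum_{I\in\mathcal T}\A(I)\mu(I)\br{g_\mu}_{I,\mu}^r\Big)^{1/r}\Big(\sum_{I\in\mathcal T}\A(I)\nu(I)\br\varphi_{I,\nu}^{r'}\Big)^{1/r'}.
\]
By \eqref{carl} and the one-parameter Carleson embedding theorem, this is at most $CK\|g\|_{L^r(\mu)}$.

We have proved that $[\mu_u,\br x^{\eps r}\nu_t]_r\le C\Lambda^l$. Here $l=|t|$ if $t\preceq u$, and $l\le|t|-1$ otherwise. Taking $\Lambda\ge C/\delta$ gives (c).
\end{proof}

\begin{lemma}\label{ainf}
Let $\eps=0$ and $\gamma=(1+\beta)/2$. For all $L$ and $\delta$ there is a coding system in which the weights $\nu_t$ belong to $A_\infty$, with constants independent of $L$, $\delta$ and $t$.
\end{lemma}

\begin{proof}
Let $B\ge100$ be large, and put
\[
\Lambda=B^{1-\beta},\qquad z_t=\sum_{i\le|t|}t_iB^{1/2-i},\qquad G_t=[z_t,z_t+B^{-|t|}),\qquad\mathcal I_t=\{G_t\}.
\]
If $t\preceq u$, then $0\le z_u-z_t\le3B^{-|t|-1/2}$, so $G_u\subset G_t$. If $t$ and $u$ first differ in position $i$, then $|z_u-z_t|\ge\frac12B^{1/2-i}$.

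Let $Z=\{z_u:|u|=L\}$. Among any three points of $Z$, two are at a distance of at most $6/B$ times the diameter of the triple. So if an interval $I$ is divided into nine equal parts, the second, fifth and eighth parts cannot all meet $Z$. Hence $I$ contains an interval $I'$ of length $|I|/27$ whose distance from $Z$ is at least $|I|/27$.

Put $d(x)=\operatorname{dist}(x,Z)+B^{-L}$ and $\rho(x)=|x-z_t|+B^{-|t|}$. Both functions are $1$-Lipschitz, and $d\le2\rho$. Define
\[
\mu_u=B^L\chi_{G_u},\qquad\psi=(d/\rho)^{p_+},\qquad\nu_t=c_tB^{|t|(1-\gamma)}\rho^{-\gamma}\psi,
\]
where $c_t$ is chosen so that $\nu_t(G_t)=1$. For $I=G_t$ we have $\psi\ge c$ on $I'$, so $c_t\le C$. Properties (a) and (b) are clear.

We claim that $\sup_I\psi\le C\inf_{I'}\psi$ for every interval $I$. Indeed, $\sup_Id\le28\inf_{I'}d$. If $\inf_I\rho\ge|I|$, then $\rho$ varies by a factor of at most $2$ on $I$, and the claim follows. Otherwise $\rho\le2|I|$ on $I$, so $\psi\ge c$ on $I'$, while $\psi\le C$ everywhere. This proves the claim. Fix $\tau>1$ with $\gamma\tau<1$. Since $\rho^{-\gamma\tau}\in A_1$ uniformly,
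\[
\Big(\frac1{|I|}\int_I(\rho^{-\gamma}\psi)^\tau\Big)^{1/\tau}\le C\sup_I\psi\,\inf_I\rho^{-\gamma}\le\frac C{|I|}\int_{I'}\rho^{-\gamma}\psi.
\]
This is the required reverse H\"older inequality.

To prove (c), put $\Delta(x)=|x-z_u|+B^{-L}$, so that $d\le\Delta$. Outside $3G_u$ we have $T(g\mu_u)\le C\Delta^{\beta-1}\|g\|_{L^r(\mu_u)}$. On $3G_u$ the weight $\nu_t$ is comparable to a constant, and the unweighted bound for $T$ gives
\[
\|T(g\mu_u)\|_{L^r(3G_u)}\le CB^{-L\beta}\|g\mu_u\|_{L^r}\le C\|\Delta^{\beta-1}\|_{L^r(3G_u)}\|g\|_{L^r(\mu_u)}.
\]
Hence $[\mu_u,\nu_t]_r^r\le C\int\Delta^{(\beta-1)r}\nu_t$.

Let $\rho_0=\rho(z_u)\ge B^{-|t|}$. Where $|x-z_u|\le\rho_0/2$, we have $\rho\approx\rho_0$ and $\psi\le C(\Delta/\rho_0)^{(1-\beta)r}$. Elsewhere we have $\Delta\ge c\max(\rho,\rho_0)$. Therefore
\begin{align*}
[\mu_u,\nu_t]_r^r&\le CB^{|t|(1-\gamma)}\int\max(\rho,\rho_0)^{(\beta-1)r}\rho^{-\gamma}\,dx\\
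&\le CB^{|t|(1-\gamma)}\rho_0^{1-\gamma-(1-\beta)r}.
\end{align*}
It follows that $[\mu_u,\nu_t]_r\le C\Lambda^{|t|}(B^{|t|}\rho_0)^{-(1-\beta)/2}$. If $t$ is not a prefix of $u$, then $B^{|t|}\rho_0\ge\frac12B^{1/2}$. So (c) holds for large $B$.
\end{proof}

We now combine the lemmas to prescribe a whole matrix of two-weight norms. Let $\eps$ and $\gamma$ be as in Lemma \ref{doubling} or Lemma \ref{ainf}, and put $\Phi(x)=\prod_{i=1}^n\br{x_i}^\eps\ge1$.

\begin{proposition}\label{model}
Let $n\ge2$, let $(K_{jk})$ be a finite matrix with positive entries, and let $\delta_0>0$. There are a number $\kappa>0$, weights $\sigma_k,w_j$ on $\R^n$ bounded by multiples of $\prod_i\br{x_i}^{-\gamma}$, disjoint sets $E_k\subset[0,1)^n$, and sets $\Omega_j$, such that:
\begin{enumerate}
\item[(i)] $\|\Phi\,\T(f\sigma_k)\|_{L^r(w_j)}\le C\kappa K_{jk}\|f\|_{L^r(\sigma_k)}$ for $p_-\le r\le p_+$;
\item[(ii)] $\sigma_k(E_k)\le1$, and $\sigma_{k'}(E_k)\le\delta_0$ for $k'\ne k$;
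\item[(iii)] $w_j(\Omega_j)\ge\frac12$, and $\Omega_j$ is a union of rectangles $R$, each of which satisfies $|R|^{\beta-1}\sigma_k(R\cap E_k)\ge\frac12\kappa K_{jk}$ for all $k$.
\end{enumerate}
With Lemma \ref{doubling}, the weights are uniformly doubling and $\int\Phi^{-q}w_j\le C$. With Lemma \ref{ainf}, the $w_j$ belong to $A_{\infty,\RR}$ uniformly.
\end{proposition}

\begin{proof}
Take $N$ with $NK_{jk}\ge1$ for all $j,k$, and apply Lemma \ref{cover} to $d_{jk}=\lceil NK_{jk}\rceil$. Put $V=\bigcup_kV_k$. Identify $H$ with the set of words of length $h$, and number the coordinates of the grid by $1,\dots,D$. Take a coding system with $L=hD$ and with $\delta$ so small that
\[
\delta P\le1,\qquad n\delta\le\delta_0,\qquad n\delta(1+2|V|)\le\tfrac12.
\]

To a point $v\in V$ attach the words
\[
u^1=v_1v_2\cdots v_D,\qquad u^2=v_Dv_{D-1}\cdots v_1,\qquad u^i=u^1\quad(i\ge3).
\]
To a line $\ell$ in direction $e$, with fixed coordinates $v_i$ for $i\ne e$, attach the words
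\[
t^1=v_1\cdots v_{e-1},\qquad t^2=v_D\cdots v_{e+1},\qquad t^i=\emptyset\quad(i\ge3).
\]
Then $\sum_i|t^i|=L-h$ for every line. Moreover, a point lies on a line if and only if $t^i\preceq u^i$ for all $i$. Put $\mu_v=\bigotimes_i\mu_{u^i}$, $\nu_\ell=\bigotimes_i\nu_{t^i}$, $G_v=\prod_iG_{u^i}$, and
\[
\sigma_k=\frac1P\sum_{v\in V_k}\mu_v,\qquad w_j=\frac1P\sum_{\ell\in\mathcal L_j}\nu_\ell,\qquad E_k=\bigcup_{v\in V_k}G_v,\qquad\kappa=\frac{N\Lambda^{L-h}}P.
\]
The last assertions of the proposition follow from the corresponding properties on the line.

By \eqref{tensor} and (c), the number $N_{\ell v}=[\mu_v,\Phi^r\nu_\ell]_r$ is at most $C\Lambda^{L-h}$ if $v\in\ell$, and at most $C\delta\Lambda^{L-h}$ otherwise. So all row and column sums of the matrix $(N_{\ell v})_{\ell\in\mathcal L_j,\,v\in V_k}$ are at most
\[
C\Lambda^{L-h}(d_{jk}+\delta P)\le CP\kappa K_{jk}.
\]
The same quantity bounds the norm of this matrix on $\ell^r$. Hence
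\begin{align*}
\|\Phi\,\T(f\sigma_k)\|_{L^r(w_j)}^r&\le\frac1P\sum_{\ell\in\mathcal L_j}\Big(\frac1P\sum_{v\in V_k}N_{\ell v}\|f\|_{L^r(\mu_v)}\Big)^r\\
&\le(C\kappa K_{jk})^r\,\frac1P\sum_{v\in V_k}\|f\|^r_{L^r(\mu_v)},
\end{align*}
which is (i).

The sets $G_v$ are disjoint, and $\mu_v([0,1)^n\setminus G_v)\le n\delta$. This gives (ii).

For (iii), fix $\ell\in\mathcal L_j$ and consider the disjoint rectangles $R=I_1\times\dots\times I_n$ with $I_i\in\mathcal I_{t^i}$. By (b), for every $v\in V\cap\ell$,
\[
\mu_v(R)=\nu_\ell(R)\ge\Lambda^{L-h}|R|^{1-\beta}.
\]
These rectangles cover $G_v$, so their total $\nu_\ell$-measure is at least $1-n\delta$. Discard $R$ if $\mu_v(R\setminus G_v)>\frac12\mu_v(R)$ for some $v\in V\cap\ell$. The discarded rectangles have total $\nu_\ell$-measure at most $2n\delta|V|$. So the remaining ones have total measure at least $\frac12$, and each of them satisfies
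\[
\sigma_k(R\cap E_k)\ge\frac1P\sum_{v\in V_k\cap\ell}\mu_v(R\cap G_v)\ge\frac{d_{jk}}{2P}\Lambda^{L-h}|R|^{1-\beta}\ge\frac{\kappa K_{jk}}2|R|^{1-\beta}.
\]
Let $\Omega_j$ be the union of the remaining rectangles over all $\ell\in\mathcal L_j$.
\end{proof}

The last lemma collects standard facts on Lorentz norms. We write $f^*_\sigma$ for the decreasing rearrangement of $f$ with respect to $\sigma$, and $f^{**}_\sigma(z)=\frac1z\int_0^zf^*_\sigma$.

\begin{lemma}\label{lorentz}
Let $p_-<p<p_+$. In this lemma the constants may also depend on $p$.
\begin{enumerate}
\item[(i)] Give the point $k\in\N$ the mass $2^k$. For finitely supported $F$ and $1\le r\le\infty$, we have $\|F\|_{L^{p,r}}\approx\|(2^{k/p}F(k))_k\|_{\ell^r}$.
\item[(ii)] Suppose that the distribution function of $F$ is the integral, or the sum, over $z$ of the distribution functions of functions $F_z$. Then, for $1\le r\le p\le s\le\infty$,
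\[
\int\|F_z\|_{L^{p,r}}^p\,dz\le\|F\|_{L^{p,r}}^p,\qquad\|F\|_{L^{p,s}}^p\le\int\|F_z\|_{L^{p,s}}^p\,dz.
\]
\item[(iii)] The Calder\'on operator
\[
S\varphi(z)=\int_0^\infty\min(y^{1/p_-},y^{1/p_+})\,\varphi(yz)\,\frac{dy}y
\]
is bounded on $L^p(0,\infty)$. If a sublinear operator $U$ has norm at most $1$ from $L^r(\sigma)$ to $L^r(w)$ for $r=p_\pm$, then $(Uf)^{**}_w\le CSf^*_\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a finite set $E\subset\N$, both $(\sum_{k\in E}2^k)^{1/p}$ and $\|(2^{k/p})_{k\in E}\|_{\ell^r}$ are comparable to $2^{\max E/p}$. Applying this to $E=\{|F|>\lambda\}$ and integrating in $\lambda$ gives (i).

The quantity $\|F\|_{L^{p,r}}^p$ is the $L^{r/p}(d\lambda/\lambda)$ norm of $\lambda^p$ times the distribution function. So (ii) is Minkowski's inequality, which is reversed when $r/p\le1$.

The boundedness of $S$ also follows from Minkowski's inequality. The estimate $(Uf)^*_w\le CSf^*_\sigma$ is Calder\'on's theorem \cite[Chapter 4, Theorem 4.11]{BS}. Since $z^{1/p_-}Sf^*_\sigma(z)$ is nondecreasing and $p_->1$, averaging over $(0,z)$ gives the estimate for $(Uf)^{**}_w$.
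\end{proof}

\noindent\textbf{Proof of Theorem 2.1.}
Take $\beta=\alpha/n$, $p_-=(1+p)/2$ and $p_+=q=p+1$. Use Lemma \ref{doubling} for (D) and Lemma \ref{ainf} for (A). By \eqref{major}, $M_{\RR,\alpha}\le\T$, and for $\alpha>0$ we have $\T f=I_{\RR,\alpha}|f|$. So it suffices to bound $\T$ from above and $M_{\RR,\alpha}$ from below.

First suppose that $a$ is finite and has positive entries. Apply Proposition \ref{model} to $K_{jk}=a_{jk}2^{-j/p-k/p'}$, with $\delta_0\sum_k2^k\le1$. Put
\begin{equation}\label{pair}
\sigma=\sum_k2^k\sigma_k,\qquad w=\sum_j2^jw_j.
\end{equation}
We show that both norms are comparable to $\kappa\|a\|_{r,s}$. Multiplying $w$ by $\kappa^{-p}$ then proves the theorem for such $a$.

\smallskip
\noindent\textbf{$\bullet$ Upper bound.}
Let $g=\T(f\sigma)\le\sum_k2^k\T(f\sigma_k)$. Define vector-valued functions on $(0,\infty)$ by
\[
\mathbf f(z)=\big(2^{k/p}f^*_{\sigma_k}(z)\big)_k,\qquad\mathbf g(z)=\big(2^{j/p}g^*_{w_j}(z)\big)_j.
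\]
Proposition \ref{model}(i), Lemma \ref{lorentz}(iii) and the subadditivity of $g\mapsto g^{**}$ give
\[
g^*_{w_j}\le C\kappa\sum_k2^kK_{jk}Sf^*_{\sigma_k}.
\]
That is, componentwise,
\begin{equation}\label{vector}
\mathbf g\le C\kappa\,a\,S\mathbf f.
\end{equation}
Give $\N\times(0,\infty)$ the product of the masses $2^k$ and Lebesgue measure. On this space, $(k,z)\mapsto f^*_{\sigma_k}(z)$ has the same distribution as $f$ has with respect to $\sigma$. The same holds for $g$ and $w$. By Lemma \ref{lorentz},
\begin{align*}
\|g\|_{L^{p,s}(w)}^p&\le C\int_0^\infty\|\mathbf g(z)\|_{\ell^s}^p\,dz\le C\kappa^p\|a\|_{r,s}^p\int_0^\infty\big(S\|\mathbf f\|_{\ell^r}\big)^p\,dz\\
&\le C\kappa^p\|a\|_{r,s}^p\int_0^\infty\|\mathbf f(z)\|_{\ell^r}^p\,dz\le C\kappa^p\|a\|_{r,s}^p\|f\|_{L^{p,r}(\sigma)}^p.
\end{align*}

\noindent\textbf{$\bullet$ Lower bound.}
Given a vector $F\ge0$, let $f=\sum_k2^{-k/p}F_k\chi_{E_k}$. By Proposition \ref{model}(ii), $\sigma(E_k)\le2^k+1$. So $\|f\|_{L^{p,r}(\sigma)}\le C\|F\|_{\ell^r}$ by Lemma \ref{lorentz}(i). By Proposition \ref{model}(iii), on $\Omega_j$ we have
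\[
M_{\RR,\alpha}(f\sigma)\ge\frac\kappa2\sum_k2^kK_{jk}2^{-k/p}F_k=\frac\kappa2\,2^{-j/p}(aF)_j.
\]
It follows that
\[
w\big(\{M_{\RR,\alpha}(f\sigma)>\kappa\lambda/2\}\big)\ge\frac12\sum_{j:\ 2^{-j/p}(aF)_j>\lambda}2^j.
\]
Lemma \ref{lorentz}(i) now gives $\|M_{\RR,\alpha}(f\sigma)\|_{L^{p,s}(w)}\ge c\kappa\|aF\|_{\ell^s}$.

\smallskip
\noindent\textbf{$\bullet$ Infinite matrices.}
Let $a_*$ be a nonzero entry of $a$, so that $a_*\le\|a\|_{r,s}$ for all $r,s$. Let $a^N$ be the $N\times N$ matrix with entries $a_{jk}+a_*N^{-2}$. Then
\[
\|a\|_{r,s}\le\sup_N\|a^N\|_{r,s}\le2\|a\|_{r,s}.
\]
Let $(\sigma^N,w^N)$ be the normalized pair constructed above for $a^N$. We will add far-apart translates of these pairs.

The number $[\mu,\nu]_p$ is the norm of $g\mapsto\nu^{1/p}T(\mu^{1/p'}g)$ on unweighted $L^p$. It therefore increases with both weights. By the Hardy--Littlewood--Sobolev theorem, or the maximal theorem if $\beta=0$, the operator $T$ maps $L^{r_1}$ to $L^{r_2}$, where $1/r_1=1/p+\beta/p'$ and $1/r_2=(1-\beta)/p$. H\"older's inequality then gives
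\[
[\mu,\nu]_p\le C\|\mu\|_{L^{1/\beta}}^{1/p'}\|\nu\|_{L^{1/\beta}}^{1/p}.
\]
Since $\gamma>\beta$, the weight $\omega=\br x^{-\gamma}$ is the limit in $L^{1/\beta}$ of its truncations to bounded intervals; for $\beta=0$ the convergence is uniform. For two truncations at a large distance $z$, the norm is $O(z^{\beta-1})$. Hence $[\omega,\omega]_p<\infty$, and $[\omega,\omega(\cdot-z)]_p\to0$ as $|z|\to\infty$.

Each of $\sigma^N,w^N$ is bounded by a multiple of $\prod_i\omega(x_i)$. By \eqref{tensor}, we can translate the pairs one after another in the $x_1$ direction so that, keeping the same names,
\[
[\sigma^N,w^{N'}]_p\le a_*2^{-N-N'},\qquad\sigma^N(Q^{N'})\le2^{-N}\qquad(N\ne N'),
\]
and $\sigma^N+w^N\le2^{-N}$ on $[-N,N]^n$. Here $Q^{N}$ is the translated unit cube of the $N$th pair. Put $\sigma=\sum_N\sigma^N$ and $w=\sum_Nw^N$. These sums are locally integrable, so they inherit (D) or (A).

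The test functions in the lower bound for the $N$th pair are supported in $Q^N$. The other weights $\sigma^{N'}$ add at most $1$ to the measure of each $E_k$. So that argument gives $\|M_{\RR,\alpha}\|_{r,s}\ge c\|a^N\|_{r,s}$ for every $N$.

For the upper bound, regard $(\R^n,w)$ as the disjoint union of the spaces $(\R^n,w^N)$. This does not change the distribution function of $\T(f\sigma)$. On the $N$th space,
\[
\T(f\sigma)\le\T(f\sigma^N)+\sum_{N'\ne N}\T(f\sigma^{N'}).
\]
By Lemma \ref{lorentz}(ii), the first terms together have $L^{p,s}$ norm at most
\[
C\sup_N\|a^N\|_{r,s}\Big(\sum_N\|f\|_{L^{p,r}(\sigma^N)}^p\Big)^{1/p}\le C\|a\|_{r,s}\|f\|_{L^{p,r}(\sigma)}.
\]
The second terms together have $L^p$ norm at most $a_*\|f\|_{L^p(\sigma)}$. Since $L^{p,r}\subset L^p\subset L^{p,s}$, with constants depending only on $p$, the proof is complete. \qed

\section{Proof of Theorem 2.2}

The constant $\mathfrak N$ depends continuously on the entries, so we may assume that they are all positive. Take $\beta=\alpha/(mn)$, and choose $p_\pm$ so that $p_-<p_i<p_+$ for all $i$. Let $K$ be the matrix obtained by placing $a^1,\dots,a^m$ side by side, and let $X_i$ be the set of columns coming from $a^i$.

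Apply Proposition \ref{model}, with Lemma \ref{doubling} and with $\delta_0$ the reciprocal of the number of columns. Denote the resulting weights by $\tilde\sigma_k$ and $w_j$, and put
\[
\sigma_i=\sum_{k\in X_i}\tilde\sigma_k,\qquad w=\kappa^{-mq}\sum_jw_j.
\]
These weights are uniformly doubling. Write $g=\mathcal M_{\RR,\alpha}(f_1\sigma_1,\dots,f_m\sigma_m)$.

\smallskip
\noindent\textbf{$\bullet$ Upper bound.}
By \eqref{major}, $g\le\prod_i\T(f_i\sigma_i)$. Define $s\in[q,\infty]$ by $1/s=1/q-1/p$. This is where we use $q\le p$. Since $\Phi\ge1$ and $\int\Phi^{-q}w_j\le C$, we have $\|\Phi^{-m}\|_{L^s(w_j)}\le C$. Let $F_i=(\|f_i\|_{L^{p_i}(\tilde\sigma_k)})_{k\in X_i}$. H\"older's inequality and Proposition \ref{model}(i) give
\[
\|g\|_{L^q(w_j)}\le C\prod_i\|\Phi\,\T(f_i\sigma_i)\|_{L^{p_i}(w_j)}\le C\kappa^m\prod_i(a^iF_i)_j.
\]
Sum the $q$th powers over $j$, and note that $\|F_i\|_{\ell^{p_i}}=\|f_i\|_{L^{p_i}(\sigma_i)}$. This gives \eqref{two} with constant $C\mathfrak N$.

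\smallskip
\noindent\textbf{$\bullet$ Lower bound.}
Given vectors $F_i\ge0$, put $f_i=\sum_{k\in X_i}F_i(k)\chi_{E_k}$. Since $\sigma_i(E_k)\le2$, we have $\|f_i\|_{L^{p_i}(\sigma_i)}\le2\|F_i\|_{\ell^{p_i}}$. Each rectangle in Proposition \ref{model}(iii) works for all columns at once. Hence
\[
g\ge(\kappa/2)^m\prod_i(a^iF_i)_j\qquad\text{on }\Omega_j.
\]
As $w_j(\Omega_j)\ge\frac12$, we get $\|g\|_{L^q(w)}\ge c\|\prod_i(a^iF_i)\|_{\ell^q}$. \qed

\section{Applications to testing conditions}

We have $\|\chi_E\|_{L^{p,1}(\sigma)}=\sigma(E)^{1/p}$. So \eqref{sets}, and with it \eqref{sawyer} when $\alpha=0$, follows from $\|M_{\RR,\alpha}\|_{1,p}<\infty$. On the matrix side,
\[
\|a\|_{1,p}=\sup_k\Big(\sum_ja_{jk}^p\Big)^{1/p},\qquad\|a\|_{p,\infty}=\sup_j\Big(\sum_ka_{jk}^{p'}\Big)^{1/p'}.
\]

\noindent\textbf{Proof of Corollary 2.3.}
For (i), apply Theorem \ref{main} to the matrix whose only nonzero row is $(k^{-1/p'})_{k\ge1}$. It has $\|a\|_{1,p}=1$ and $\|a\|_{p,\infty}=\infty$.

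For (ii), take $a_{jk}=(1+|j-k|)^{-1}$. The sequence $(1+|k|)^{-1}$ lies in $\ell^\tau$ for every $\tau>1$. By Young's inequality, $\|a\|_{r,s}<\infty$ whenever $r<s$. Testing on the indicator of $\{1,\dots,N\}$ gives $\|a\|_{p,p}\ge c\log N$ for every $N$. \qed

\begin{remark}
For $I_{\RR,\alpha}$, the weak type bound in (ii) implies, by duality, that
\[
\|I_{\RR,\alpha}(\chi_Ew)\|_{L^{p'}(\sigma)}\le Cw(E)^{1/p'}
\]
for every measurable $E$. So the forward and dual testing conditions both hold on all sets, and the norm inequality still fails. For the one-parameter fractional integral, these two conditions on cubes are sufficient \cite{S4}.
\end{remark}

One might hope to repair the testing conditions by applying the operator several times before testing. No fixed number of iterations controls the norm.

\begin{corollary}\label{iter}
Let $n\ge2$, $0<\alpha<n$, $h\in\N$ and $A>0$. There are weights $\sigma,w$, with doubling constants depending only on $n$ and $\alpha$, such that the operator $Uf=I_{\RR,\alpha}\big(w\,I_{\RR,\alpha}(f\sigma)\big)$ has norm at least $A$ on $L^2(\sigma)$, while
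\[
\|U^h\chi_E\|_{L^2(\sigma)}\le\sigma(E)^{1/2}\qquad\text{for every measurable set }E.
\]
\end{corollary}

\begin{proof}
Take $p=2$, and let $a$ be the $N\times N$ matrix with all entries equal to $\lambda/N$. Use the pair \eqref{pair}, with $w$ multiplied by $\kappa^{-2}$. The norm of $U$ is the square of the two-weight norm of $I_{\RR,\alpha}$, so it is at least $c\lambda^2$. Fix $\lambda$ with $c\lambda^2\ge A$.

The exponents $p_-=3/2$ and $p_+=3$ are conjugate. By duality, Proposition \ref{model}(i), without the factor $\Phi$, also holds with $\sigma_k$ and $w_j$ exchanged. So \eqref{vector} holds for the adjoint operator, with $a$ replaced by its transpose, which is again $a$.

Apply these two inequalities $h$ times each. The vector of rearrangements of $U^hf$ is then at most $C^ha^{2h}S^{2h}\mathbf f$. As in the proof of Theorem \ref{main},
\[
\|U^hf\|_{L^2(\sigma)}\le C^h\|a^{2h}\|_{1,2}\|f\|_{L^{2,1}(\sigma)}=C^h\lambda^{2h}N^{-1/2}\|f\|_{L^{2,1}(\sigma)}.
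\]
It remains to take $N$ large.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMPVZ} N. Arcozzi, P. Mozolyako, G. Psaromiligkos, A. Volberg and P. Zorin-Kranich, \emph{Bi-parameter Carleson embeddings with product weights}, arXiv:1906.11150.

\bibitem{BCSTT} A. Basit, A. Chernikov, S. Starchenko, T. Tao and C.-M. Tran, \emph{Zarankiewicz's problem for semilinear hypergraphs}, Forum Math. Sigma \textbf{9} (2021), e59.

\bibitem{BS} C. Bennett and R. Sharpley, \emph{Interpolation of Operators}, Academic Press, 1988.

\bibitem{CXY} M. Cao, Q. Xue and K. Yabuta, \emph{On multilinear fractional strong maximal operator associated with rectangles and multiple weights}, Rev. Mat. Iberoam. \textbf{33} (2017), 555--572; arXiv:1504.03420.

\bibitem{C} L. Carleson, \emph{A counterexample for measures bounded on $H^p$ for the bi-disc}, Mittag-Leffler Report No.~7, 1974.

\bibitem{Ch} B. Chazelle, \emph{Lower bounds for orthogonal range searching: I. The reporting case}, J. ACM \textbf{37} (1990), 200--212.

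\bibitem{F} R. Fefferman, \emph{Strong differentiation with respect to measures}, Amer. J. Math. \textbf{103} (1981), 33--40.

\bibitem{GLPT} L. Grafakos, L. Liu, C. P\'erez and R. H. Torres, \emph{The multilinear strong maximal function}, J. Geom. Anal. \textbf{21} (2011), 118--149.

\bibitem{J} B. Jawerth, \emph{Weighted inequalities for maximal operators: linearization, localization and factorization}, Amer. J. Math. \textbf{108} (1986), 361--414.

\bibitem{JMZ} B. Jessen, J. Marcinkiewicz and A. Zygmund, \emph{Note on the differentiability of multiple integrals}, Fund. Math. \textbf{25} (1935), 217--234.

\bibitem{K} J.-P. Kahane, \emph{Trois notes sur les ensembles parfaits lin\'eaires}, Enseign. Math. \textbf{15} (1969), 185--192.

\bibitem{KT} S. Kakaroumpas and S. Treil, \emph{``Small step'' remodeling and counterexamples for weighted estimates with arbitrarily ``smooth'' weights}, Adv. Math. \textbf{376} (2021), 107450.

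\bibitem{L} A. K. Lerner, \emph{Failure of the linear $A_2$ bound for the strong maximal operator}, arXiv:2609.14008.

\bibitem{MPV} P. Mozolyako, G. Psaromiligkos and A. Volberg, \emph{Counterexamples for bi-parameter Carleson embedding}, arXiv:1906.11145.

\bibitem{OR} S. Ombrosi and G. Rey, \emph{Improved weighted bounds for the strong maximal function}, arXiv:2609.17246.

\bibitem{PP} M. Paparizos and G. Psaromiligkos, \emph{Weighted Carleson embedding on product of trees in general dimension}, arXiv:2611.29082.

\bibitem{P} C. P\'erez, \emph{A remark on weighted inequalities for general maximal operators}, Proc. Amer. Math. Soc. \textbf{119} (1993), 1121--1126.

\bibitem{S1} E. T. Sawyer, \emph{A characterization of a two-weight norm inequality for maximal operators}, Studia Math. \textbf{75} (1982), 1--11.

\bibitem{S2} E. T. Sawyer, \emph{Two weight norm inequalities for certain maximal and integral operators}, Lecture Notes in Math. \textbf{908}, Springer, 1982, 102--127.

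\bibitem{S3} E. T. Sawyer, \emph{Weighted inequalities for the two-dimensional Hardy operator}, Studia Math. \textbf{82} (1985), 1--16.

\bibitem{S4} E. T. Sawyer, \emph{A characterization of two weight norm inequalities for fractional and Poisson integrals}, Trans. Amer. Math. Soc. \textbf{308} (1988), 533--545.

\bibitem{SW} E. T. Sawyer and Z. Wang, \emph{Weighted inequalities for product fractional integrals}, arXiv:1702.03870.

\bibitem{TY} H. Tanaka and K. Yabuta, \emph{The $n$-linear embedding theorem for dyadic rectangles}, Ann. Acad. Sci. Fenn. Math. \textbf{44} (2019), 29--39.

\end{thebibliography}
\end{document}
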